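\documentclass[11pt]{article}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title{\bfseries The Logarithm in Pisier's Factorization Theorem Is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Pisier proved in 1980 that a finite-dimensional normed space is at
Banach--Mazur distance $O(\tau\log(2\tau))$ from Euclidean space, where
$\tau$ is the product of the cotype $2$ constants of the space and its
dual. We show that this order is attained. As a consequence, the duality
between type $2$ and cotype $2$ can lose a full factor $\log n$ in
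dimension $n$.
\end{abstract}

\section{Introduction}

Let $X$ be a real normed space of finite dimension $n$, and let $d(X)$ be
its Banach--Mazur distance to $\ell_2^n$. The cotype $2$ constant $C_2(X)$
and the type $2$ constant $T_2(X)$ are the best constants in
\[
\frac1{C_2(X)^2}\sum_l\|x_l\|^2
\le
\E\left\|\sum_l\varepsilon_lx_l\right\|^2
\le
T_2(X)^2\sum_l\|x_l\|^2,
\]
where $(x_l)$ runs over finite sequences in $X$ and the $\varepsilon_l$
are independent uniform signs. Write $K(X)$ for the norm of the Rademacher
projection on $L_2(X)$.

These quantities are linked by three classical inequalities,
\[
d(X)\le T_2(X)C_2(X),
\qquad
T_2(X)\le K(X)C_2(X^*),
\qquad
K(X)\le C\log(2d(X)),
\tag{1.1}
\]
due respectively to Kwapie\'n \cite{Kwapien1972}, Maurey and Pisier
\cite{MaureyPisier1976}, and Pisier \cite{Pisier1980}. Here and below,
$c$ and $C$ are positive universal constants whose values may change.
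Together the inequalities give
\[
d(X)\le C\tau\log(2\tau),
\qquad
\tau=C_2(X)C_2(X^*).
\tag{1.2}
\]
This is the finite-dimensional form of Pisier's factorization theorem: an
approximable operator from $X$ to $Y$ factors through a Hilbert space
whenever $X^*$ and $Y$ have cotype $2$; see \cite{Pisier1980} and
\cite[Chapter 4]{Pisier1986}.

As far as we know, it has remained open whether the logarithm in (1.2) can
be removed or reduced. Bourgain \cite{Bourgain1984} showed that the last
inequality in (1.1) is sharp; see also \cite{IRRRY2020}. That does not
decide the question, because sharpness of (1.2) requires all three
inequalities to be sharp in one space. The usual test case gives no
obstruction either, since $d(\ell_\infty^n)=C_2(\ell_\infty^n)=\sqrt n$.
We prove that the whole logarithm is needed.

\begin{theorem}\label{thm:main}
Whenever $s\ge3$ and $\log^2s\le t\le s$, there is a normed space $X$ of
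dimension at most $Cs^8$ with
\[
C_2(X)\le Cs,
\qquad
C_2(X^*)\le Ct,
\qquad
d(X)\ge\tfrac12\,st\log s.
\]
In particular, the supremum of $d(X)$ over all finite-dimensional spaces
with $C_2(X)C_2(X^*)\le\tau$ has order $\tau\log\tau$ as $\tau\to\infty$.
\end{theorem}

The last assertion follows from (1.2) and the case $s=t$. Gaussian cotype
$2$ constants do not exceed the Rademacher ones, so the examples serve for
them as well. We do not determine the optimal bound when $t<\log^2s$.

By (1.1) and John's bound $d(X)\le\sqrt n$, one always has
\[
T_2(X)\le C\log(2n)\,C_2(X^*).
\]
The space $\ell_\infty^n$ shows that a factor $\sqrt{\log n}$ is needed
here. Apply Theorem~\ref{thm:main} with $s=t=(n/C)^{1/8}$, and take the
$\ell_2$-sum with a Euclidean space to reach dimension $n$. This leaves
both cotype constants unchanged, and Kwapie\'n's inequality gives the
following.

\begin{corollary}\label{cor:duality}
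For all large $n$, there is an $n$-dimensional normed space $X$ with
\[
d(X)\ge c\log n\cdot C_2(X)C_2(X^*)
\qquad\text{and}\qquad
T_2(X)\ge c\log n\cdot C_2(X^*).
\]
\end{corollary}

The proof starts from the imaginary Riesz product of Bourgain's example
\cite{Bourgain1984}, with the Johnson--Lindenstrauss lemma in place of his
random sampling of characters. To an $\ell_2$-sum of such spaces we add
long vectors along one orthonormal basis and long functionals along a
second, nearly unbiased one. They force a large distance to Euclidean
space, while the Riesz product saves a factor $\sqrt{\log s}$ in each
cotype constant. The device of imposing $\ell_\infty$ constraints in a
Hadamard-type basis, at only a subgaussian cost to Rademacher sums, appears
in Wu \cite{Wu2026}. We use it in a space and its dual simultaneously.

\subsection*{Statement on A.I. Use}
The construction and this text were produced by an A.I. system (Claude).
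They have not been checked by a human referee.

\section{Proof of Theorem 1.1}

Euclidean norms are written $|\cdot|$, and dual spaces are identified
through the Euclidean inner product. We use the following standard facts.
For a normed space $E$,
\[
C_2(E^*)\le T_2(E)\le d(E),
\qquad
T_2(\ell_2^m(E))=T_2(E).
\]
The maximum of the absolute values of $M$ linear functionals is a seminorm
with type $2$ constant at most $C\sqrt{\log(2M)}$. The type $2$ constant of
the maximum of two seminorms is at most the sum of their constants.

Let $k=2^\kappa$ be the largest power of two with $k\le\log^2s$. Put
$J=\F_2^\kappa$ and $\delta=e^{-\sqrt k}$. Then
\[
|J|=k\le t,
\qquad
\delta^{-1}\le s,
\qquad
\sqrt k\ge\tfrac12\log s.
\tag{2.1}
\]
Throughout, an index $\theta\in\{0,1\}$ distinguishes a space from its
dual.

\medskip
\noindent\textbf{The Riesz product.}
For $u\in\R^J$, set
\[
p(u)=\bigotimes_{j\in J}(1,u_j)
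=\Bigl(\prod_{j\in A}u_j\Bigr)_{A\subset J}
\in(\R^2)^{\otimes J},
\qquad
h(u)=\prod_{j\in J}(1+u_j^4)^{1/4}.
\]
Let $P_0$ be the projection onto the coordinates $A$ for which $|A|$ is odd
and at least $3$. Let $P_1$ be $P_0$ followed by multiplication of
coordinate $A$ by $(-1)^{(|A|-1)/2}$. Expanding the product, and using
$(1+u_j^2v_j^2)^2\le(1+u_j^4)(1+v_j^4)$, we get
\[
\bigl|\langle u,v\rangle+\langle P_0p(u),P_1p(v)\rangle\bigr|
=
\Bigl|\operatorname{Im}\prod_{j\in J}(1+iu_jv_j)\Bigr|
\le h(u)h(v).
\tag{2.2}
\]

We now reduce the dimension. By the Johnson--Lindenstrauss lemma
\cite{JL1984}, for any $M$ vectors in a Euclidean unit ball there is a
linear map into $\R^D$, with $D\le C\delta^{-2}\log(2M)$, that changes
their inner products and squared norms by at most $\delta$. Let
$\mathcal N$ be the set of tensors $\bigotimes_jq_j$ in which each $q_j$ is
a vertex of a fixed regular $4k$-gon inscribed in the unit circle. Then
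$|\mathcal N|\le(4k)^k$. Since $\cos^k(\pi/4k)\ge1/2$, every product tensor
of norm one lies in $2\conv\mathcal N$. Applying the lemma to
$P_0\mathcal N\cup P_1\mathcal N$ gives a linear map $\Gamma$ into $\R^D$,
where
\[
D\le C\delta^{-2}k\log(4k)\le Cs^3,
\]
such that, for all product tensors $p,p'$ and all $\theta,\theta'$,
\[
\bigl|\langle\Gamma P_\theta p,\Gamma P_{\theta'}p'\rangle
-\langle P_\theta p,P_{\theta'}p'\rangle\bigr|
\le4\delta|p||p'|.
\tag{2.3}
\]

Put $V=\R^J\oplus\R^D$, and define
\[
\Lambda_\theta p=\bigl((p_{\{j\}})_{j\in J},\,\Gamma P_\theta p\bigr)\in V,
\qquad
F_\theta(u)=\Lambda_\theta p(u)=\bigl(u,\Gamma P_\theta p(u)\bigr).
\]
By (2.3), $|\Lambda_\theta p|^2\le(1+4\delta)|p|^2\le4|p|^2$ for every
product tensor $p$. With
\[
\omega(u)=h(u)+2\sqrt\delta\,|p(u)|,
\]
we deduce from (2.2) and (2.3) that
\[
|\langle F_0(u),F_1(v)\rangle|\le\omega(u)\omega(v),
\qquad
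|F_\theta(u)|\le\delta^{-1/2}\omega(u).
\tag{2.4}
\]

The set $\{F_1(v)/\omega(v):v\in\R^J\}$ contains a Euclidean
$\sqrt\delta$-net $\mathcal G$ with $|\mathcal G|\le\exp(Ck^{3/2})$. To see
this, put $q_j=(1,v_j)/\sqrt{1+v_j^2}$, so that
\[
\frac{F_1(v)}{\omega(v)}
=
\frac{\Lambda_1\bigl(\bigotimes_jq_j\bigr)}
{\prod_j\|q_j\|_4+2\sqrt\delta}.
\]
For the metric $\sum_j|q_j-q_j'|$, telescoping shows that the numerator is
$2$-Lipschitz and the denominator is $1$-Lipschitz. The numerator has norm
at most $2$, so the quotient is $(2/\delta)$-Lipschitz. It therefore
suffices to let each $q_j$ range over a net of mesh $\delta^{3/2}/(2k)$ in
the open right half-circle. This gives at most $(Ck\delta^{-3/2})^k$
points, as claimed.

Let $V_0$ be $V$ with the norm
\[
\|z\|_{V_0}
=
\max\Bigl\{\sqrt\delta\,|z|,\ \max_{g\in\mathcal G}|\langle z,g\rangle|\Bigr\},
\]
and let $V_1=V_0^*$. By (2.4),
$\sqrt\delta\,|z|\le\|z\|_{V_0}\le\delta^{-1/2}|z|$. Hence
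\[
T_2(V_0)\le Ck^{3/4}\le Ct,
\qquad
T_2(V_1)\le d(V_1)\le\delta^{-1}\le s.
\tag{2.5}
\]
Also by (2.4), $\|F_0(u)\|_{V_0}\le\omega(u)$. The unit ball of $V_1$
contains $\mathcal G$ and the Euclidean ball of radius $\sqrt\delta$, so
$\|F_1(u)\|_{V_1}\le2\omega(u)$.

Suppose that $u$ is random, with independent coordinates and
$\sum_j\E u_j^4\le1$. Then $\sum_j\E u_j^2\le\sqrt k$, and therefore
\[
\E h(u)^4=\prod_j(1+\E u_j^4)\le e,
\qquad
\E|p(u)|^2=\prod_j(1+\E u_j^2)\le\delta^{-1}.
\]
Thus $\E\omega(u)^2\le2\sqrt e+8\le12$. For every such $u$ we obtain
\[
\E\|F_\theta(u)\|_{V_\theta}^2\le48
\qquad(\theta=0,1).
\tag{2.6}
\]

\medskip
\noindent\textbf{Two bases.}
Set
\[
a_0=k^{1/4}t,
\qquad
a_1=k^{1/4}s,
\]
and let $m$ be the least power of two with $m\ge4a_0^2a_1^2$. Then
$2k\le m\le8s^5$. Let $\F$ be the field with $m$ elements, and fix an
$\F_2$-linear surjection $(\varphi,\pi):\F\to\F_2\times J$. For
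$\alpha\in\F$ and $j\in J$, define
\[
w^\theta_{\alpha,j}
=
\frac1{\sqrt m}\sum_{x\in\F}
(-1)^{\varphi(\theta x^3+\alpha x)}\,
e_{x,\,j+\pi(\theta x^3+\alpha x)}
\in\R^{\F\times J}.
\]
Each of these vectors has exactly one nonzero coordinate in each block
$\{x\}\times J$. If $\alpha\ne\alpha'$, the equation
$\pi((\alpha+\alpha')x)=j+j'$ has $m/k$ solutions. Hence
\[
\bigl|\supp w^\theta_{\alpha,j}\cap\supp w^\theta_{\alpha',j'}\bigr|
=\frac mk
\qquad(\alpha\ne\alpha').
\tag{2.7}
\]

With $R(x)=(\theta+\theta')x^3+(\alpha+\alpha')x$, computed in $\F$, we have
\[
\langle w^\theta_{\alpha,j},w^{\theta'}_{\alpha',j'}\rangle
=
\frac1{mk}\sum_{\eta\in J}(-1)^{\eta\cdot(j+j')}S_\eta,
\qquad
S_\eta=\sum_{x\in\F}(-1)^{(\varphi+\eta\cdot\pi)(R(x))}.
\]
The functional $\varphi+\eta\cdot\pi$ is nonzero, so it has the form
$y\mapsto\Tr(\gamma y)$ with $\gamma\ne0$, where $\Tr:\F\to\F_2$ is the
trace. If $\theta=\theta'$, then $S_\eta=m$ for $\alpha=\alpha'$ and
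$S_\eta=0$ otherwise. It follows that $(w^\theta_{\alpha,j})_{\alpha,j}$ is
an orthonormal basis of $\R^{\F\times J}$ for each $\theta$.

If $\theta\ne\theta'$, we use the classical computation for Gold sequences
\cite{Gold1968}. Since $\Tr(y)=\Tr(y^2)$,
\[
S_\eta^2
\le
\sum_{b\in\F}\Bigl|\sum_{x\in\F}(-1)^{\Tr(\gamma(x^2b+xb^2))}\Bigr|
=
\sum_{b\in\F}\Bigl|\sum_{x\in\F}(-1)^{\Tr(x^2(\gamma b+\gamma^2b^4))}\Bigr|
\le4m.
\]
Indeed, squaring permutes $\F$, so the inner sum vanishes unless
$\gamma b+\gamma^2b^4=0$. Thus
\[
|\langle w^0_{\alpha,j},w^1_{\alpha',j'}\rangle|
\le\frac2{\sqrt m}
\le\frac1{a_0a_1}.
\tag{2.8}
\]

\medskip
\noindent\textbf{The space.}
We work in
\[
\mathcal H=V^{\F}=\R^{\F\times J}\oplus(\R^D)^{\F},
\qquad
\dim\mathcal H=m(k+D)\le Cs^8,
\]
and take all polars there. Let $B_\theta$ be the unit ball of
$\ell_2^m(V_\theta)$, so that $B_1=B_0^\circ$. Put
\[
K_\theta=a_\theta\conv\{\pm w^\theta_{\alpha,j}:\alpha\in\F,\ j\in J\},
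\qquad
W_\theta=B_\theta\cap K_{1-\theta}^\circ.
\]
By (2.8), $K_\theta\subset K_{1-\theta}^\circ$. The space $X=X_0$ is
$\mathcal H$ with unit ball
\[
Q_0=\conv(K_0\cup W_0).
\]
Its dual $X_1=X^*$ has unit ball $Q_1=K_0^\circ\cap\conv(B_1\cup K_1)$.
For both values of $\theta$,
\[
K_\theta\cup W_\theta\subset Q_\theta\subset K_\theta+2W_\theta.
\tag{2.9}
\]
Only the second inclusion for $\theta=1$ needs comment. Any $g\in Q_1$ can
be written as $g=y+z$ with $y\in K_1$ and $z\in B_1$. Both $g$ and $y$
belong to $K_0^\circ$, so $z\in B_1\cap2K_0^\circ\subset2W_1$.

\medskip
\noindent\textbf{The distance.}
Suppose that an invertible operator $T$ on $\mathcal H$ satisfies
$|Tz|\le\|z\|_X\le d\,|Tz|$ for all $z$. Then $S=(T^{-1})^*$ satisfies
$|Sg|\le d\,\|g\|_{X^*}$. By (2.9),
\[
|Tw^0_{\alpha,j}|\le\frac1{a_0},
\qquad
|Sw^1_{\alpha,j}|\le\frac d{a_1}.
\]
Let $\Pi$ be the orthogonal projection onto $\R^{\F\times J}$. Computing
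one Hilbert--Schmidt norm in each of the two bases gives
\[
mk
=\langle T\Pi,S\Pi\rangle_{\mathrm{HS}}
\le\|T\Pi\|_{\mathrm{HS}}\|S\Pi\|_{\mathrm{HS}}
\le\frac{mk\,d}{a_0a_1}.
\]
In view of (2.1),
\[
d(X)\ge a_0a_1=\sqrt k\,st\ge\tfrac12\,st\log s.
\tag{2.10}
\]

\medskip
\noindent\textbf{The cotype constants.}
We claim that, for $\theta=0,1$,
\[
C_2(X_\theta^*)
\le
C\left(a_\theta k^{-1/4}+k+T_2(V_\theta)+\sqrt{\log s}\right).
\tag{2.11}
\]
Fix $\theta$ and a finite sequence $(g_l)$ in $X_\theta^*$ with
$\E\|\sum_l\varepsilon_lg_l\|_{X_\theta^*}^2=1$. For a symmetric compact
convex set $A\subset\mathcal H$, write
$N_A(g)=\max_{z\in A}\langle g,z\rangle$. By (2.9),
\[
N_{W_\theta}(g)\le\|g\|_{X_\theta^*}\le N_{K_\theta}(g)+2N_{W_\theta}(g).
\tag{2.12}
\]

The norm with unit ball $W_\theta$ is the maximum of the norm of
$\ell_2^m(V_\theta)$ and the seminorm $N_{K_{1-\theta}}$. This seminorm is
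given by $mk\le8s^6$ functionals, so its type $2$ constant is at most
$C\sqrt{\log s}$. Passing to the dual norm $N_{W_\theta}$, and using the
first inequality in (2.12), we get
\[
\Bigl(\sum_lN_{W_\theta}(g_l)^2\Bigr)^{1/2}
\le T_2(V_\theta)+C\sqrt{\log s}.
\tag{2.13}
\]

To treat $N_{K_\theta}$, choose vectors $y_l=\pm w^\theta_{\alpha_l,j_l}$
and numbers $c_l\ge0$ with $\sum_lc_l^2=1$ such that
\[
\Bigl(\sum_lN_{K_\theta}(g_l)^2\Bigr)^{1/2}
=a_\theta\sum_lc_l\langle g_l,y_l\rangle.
\]
We use the standard dual description of cotype. If $\Phi$ is any
$\mathcal H$-valued function of the signs with
\[
\E[\varepsilon_l\Phi]=c_ly_l\quad\text{for all }l,
\tag{2.14}
\]
then
\[
\Bigl(\sum_lN_{K_\theta}(g_l)^2\Bigr)^{1/2}
=a_\theta\,\E\Bigl\langle\sum_l\varepsilon_lg_l,\Phi\Bigr\rangle
\le a_\theta\|\Phi\|_{L_2(X_\theta)}.
\tag{2.15}
\]
We construct such a function as a sum $\Phi=\Phi'+\Phi''$.

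For $\alpha\in\F$ let $\mu_\alpha=\sum_{l:\alpha_l=\alpha}c_l^2$. Call $l$
heavy if $\mu_{\alpha_l}>1/k$, and light otherwise. Put
\[
\Phi'=\sum_{l\text{ heavy}}\varepsilon_lc_ly_l,
\qquad
\xi=\sum_{l\text{ light}}\varepsilon_lc_ly_l.
\]
Fewer than $k$ values of $\alpha$ satisfy $\mu_\alpha>1/k$. Hence $\Phi'$
lies in the span of at most $k^2$ of the orthonormal vectors
$w^\theta_{\alpha,j}$. As $K_\theta\subset Q_\theta$, the Cauchy--Schwarz
inequality gives $a_\theta\|\Phi'\|_{X_\theta}\le k|\Phi'|$. Since
$\E|\Phi'|^2\le1$,
\[
a_\theta\|\Phi'\|_{L_2(X_\theta)}\le k.
\tag{2.16}
\]

For $x\in\F$, let $\xi_x=(\xi_{x,j})_{j\in J}$ be the corresponding block
of $\xi$. Each $y_l$ has only one nonzero coordinate in this block. The
coordinates of $\xi_x$ are therefore Rademacher sums over disjoint sets of
signs, and in particular they are independent. Define $\sigma_x\ge0$ by
\[
\sigma_x^4=\sum_j\E\xi_{x,j}^4\le3\sum_j(\E\xi_{x,j}^2)^2.
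\]
Summing over $x$, and using (2.7) for the pairs with
$\alpha_l\ne\alpha_{l'}$, we find
\[
\sum_x\sigma_x^4
\le
\frac3{m^2}\sum_{l,l'\text{ light}}c_l^2c_{l'}^2\,
|\supp y_l\cap\supp y_{l'}|
\le
\frac3m\Bigl(\frac1k+\sum_{\alpha:\,\mu_\alpha\le1/k}\mu_\alpha^2\Bigr)
\le\frac6{mk}.
\]
By Cauchy--Schwarz, $\sum_x\sigma_x^2\le\sqrt{6/k}$. Now set
\[
\Phi''=\bigl(\sigma_xF_\theta(\xi_x/\sigma_x)\bigr)_{x\in\F},
\]
where the block is taken to be zero if $\sigma_x=0$. Estimate (2.6) applies
to each $\xi_x/\sigma_x$, and yields
\[
\E\|\Phi''\|_{\ell_2^m(V_\theta)}^2
\le48\sum_x\sigma_x^2
\le Ck^{-1/2}.
\tag{2.17}
\]

By the definition of $F_\theta$, the difference $\Phi''-\xi$ is a linear
combination of the products $\prod_{j\in A}\xi_{x,j}$, $|A|\ge3$, with
nonrandom coefficients in $(\R^D)^{\F}$. For each $l$, such a product has a
mean-zero factor that is independent of $\varepsilon_l$ and the other
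factors jointly. Hence $\E[\varepsilon_l(\Phi''-\xi)]=0$, and
$\Phi=\Phi'+\Phi''$ satisfies (2.14).

Moreover, $K_{1-\theta}$ is orthogonal to $(\R^D)^{\F}$, so
$N_{K_{1-\theta}}(\Phi'')=N_{K_{1-\theta}}(\xi)$. By (2.8) we have
$N_{K_{1-\theta}}(y_l)\le1/a_\theta$. The type $2$ bound for this seminorm
then gives
\[
\E N_{K_{1-\theta}}(\Phi'')^2\le\frac{C\log s}{a_\theta^2}.
\]
Together with (2.17) and the inclusion $W_\theta\subset Q_\theta$, this
shows that
\[
a_\theta\|\Phi''\|_{L_2(X_\theta)}
\le C\left(a_\theta k^{-1/4}+\sqrt{\log s}\right).
\tag{2.18}
\]
The claim (2.11) follows from (2.12), (2.13), (2.15), (2.16) and (2.18).

Finally, $a_0k^{-1/4}=t$ and $a_1k^{-1/4}=s$, while $k$ and $\sqrt{\log s}$
are both at most $t\le s$. Inserting (2.5) into (2.11), we conclude that
\[
C_2(X^*)=C_2(X_0^*)\le Ct,
\qquad
C_2(X)=C_2(X_1^*)\le Cs.
\]
With (2.10), this completes the proof of Theorem~\ref{thm:main}. \qed

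\begin{thebibliography}{9}

\bibitem{Bourgain1984}
J.~Bourgain,
On martingales transforms in finite dimensional lattices with an appendix
on the $K$-convexity constant,
\emph{Math. Nachr.} \textbf{119} (1984), 41--53.

\bibitem{Gold1968}
R.~Gold,
Maximal recursive sequences with 3-valued recursive cross-correlation
functions,
\emph{IEEE Trans. Inform. Theory} \textbf{14} (1968), 154--156.

\bibitem{IRRRY2020}
S.~Iyer, A.~Rao, V.~Reis, T.~Rothvoss and A.~Yehudayoff,
An elementary exposition of Pisier's inequality,
arXiv:2009.10754 (2020).

\bibitem{JL1984}
W.~B. Johnson and J.~Lindenstrauss,
Extensions of Lipschitz mappings into a Hilbert space,
\emph{Contemp. Math.} \textbf{26} (1984), 189--206.

\bibitem{Kwapien1972}
S.~Kwapie\'n,
Isomorphic characterizations of inner product spaces by orthogonal series
with vector valued coefficients,
\emph{Studia Math.} \textbf{44} (1972), 583--595.

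\bibitem{MaureyPisier1976}
B.~Maurey and G.~Pisier,
S\'eries de variables al\'eatoires vectorielles ind\'ependantes et
propri\'et\'es g\'eom\'etriques des espaces de Banach,
\emph{Studia Math.} \textbf{58} (1976), 45--90.

\bibitem{Pisier1980}
G.~Pisier,
Un th\'eor\`eme sur les op\'erateurs lin\'eaires entre espaces de Banach
qui se factorisent par un espace de Hilbert,
\emph{Ann. Sci. \'Ecole Norm. Sup.} (4) \textbf{13} (1980), 23--43.

\bibitem{Pisier1986}
G.~Pisier,
\emph{Factorization of Linear Operators and Geometry of Banach Spaces},
CBMS Regional Conference Series in Mathematics 60, Amer. Math. Soc., 1986.

\bibitem{Wu2026}
X.~Wu,
A counterexample to Talagrand's operator cotype problem,
arXiv:2609.19731 (2026).

\end{thebibliography}

\end{document}
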